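\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor*}{Corollary}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Cp}{Cap}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\UU}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\tm}{t_{\mathrm{mix}}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Sharp tails for loop-erased random walk]{Sharp tails for loop-erased random walk on a torus in dimensions 4 and above}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

At and above its critical dimension, a lattice model is expected to imitate the same model on the complete graph, up to powers of a logarithm at the critical dimension itself. Theorems of this kind usually describe typical behavior. One may ask whether the imitation persists for rare events, and how rare they may be. We answer this question for the length of loop-erased random walk on a torus.

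Let $\TT=\ZZ^d/(N\ZZ)^d$ with $N\ge3$, and let $n=N^d$. Run a random walk from $b$ until it reaches $e$ and erase its loops as they are created. Call the resulting path $L$ and its number of vertices $\#L$. It is distributed as the path from $b$ to $e$ in the uniform spanning tree $\UU$ of $\TT$ (see \cite{W96}). On the complete graph with $n$ vertices and $e$ uniform, $\PP(\#L>r)=\prod_{i\le r}(1-i/n)$. Thus $-\log\PP(\#L>r)\sim r^2/2n$ in the whole range $1\ll r\ll n$.

Benjamini and Kozma \cite{BK} proved that on the torus
\[
\PP(\#L>\lambda N^{d/2})\le Ce^{-c\lambda}\quad(d\ge5),\qquad
\PP(\#L>\lambda N^{2+\epsilon})\le Ce^{-c\lambda}\quad(d=4).
\]
They remarked, without giving the proof, that $\lambda$ may be replaced by $\lambda^2$ on the right. For $d\ge5$, uniform $e$ and $\lambda\ge N^{-1/2}$ they also showed $\PP(\#L\le\lambda N^{d/2})\le C\lambda\log\lambda^{-1}$, and predicted that the truth is $\lambda^2$.

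The typical behavior is by now well understood. Peres and Revelle \cite{PR} proved that $\#L/N^{d/2}$ has a Rayleigh limit for $d\ge5$. Schweinsberg \cite{S09} did the same for $d=4$ with the normalization $N^2\log^{1/6}N$ conjectured in \cite{BK}, multiplied by a sequence bounded away from $0$ and $\infty$. For $d\ge5$ the diameter of $\UU$ is of order $N^{d/2}$ \cite{MNS}, and $\UU$ converges to the continuum random tree as a metric measure space \cite{ANS}. Hutchcroft and Sousi \cite{HS} conjectured that for $d=4$ the diameter is of order $N^2\log^{1/6}N$. For the tree of $\ZZ^4$ see \cite{HS} and the recent work of Liu \cite{Liu}. The conjecture of \cite{BK} on general transitive graphs was recently proved by Cai \cite{Cai}. As far as we know, the constant in the tail was not known in any dimension, and for $d=4$ no exponential tail bound was known at the correct scale.

To state the results put $\psi(x)=\log^{1/3}x$ if $d=4$ and $\psi\equiv1$ if $d\ge5$, and let
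\[
a_N=\sqrt{n\,\psi(\sqrt n)},\qquad
\Psi(r)=\frac{r^2}{n\,\psi(\min\{r,n/r\})}.
\]
So $a_N$ is $N^{d/2}$ for $d\ge5$ and a constant times $N^2\log^{1/6}N$ for $d=4$. Two constants $\alpha,\beta\in(0,\infty)$ of the infinite lattice enter. Of the first $t$ steps of a simple random walk on $\ZZ^d$, about $\alpha t/\psi(t)$ survive loop-erasure. The first $k$ steps of the loop-erased walk have capacity about $\beta k/\psi(k)^2$. The precise statements are (K1) and (K2) in the appendix. Let $\chi=\beta/\alpha$. For $d=4$ one has $\alpha\beta=\pi^2/12$ \cite{LSW,Liu}, so that $\chi=\pi^2/(12\alpha^2)$.

\begin{thm}\label{thm:main}
Let $d\ge4$ and let $e$ be uniform in $\TT$. If $\min\{r,n/r\}\to\infty$ then
\[
-\log\PP(\#L>r)=(1+o(1))\,\frac\chi2\,\Psi(r).
\]
Further, $c\Psi(r)\le-\log\PP(\#L>r)\le C\Psi(r)$ for all $N$ and all $1\le r<n$.
\end{thm}

This one formula covers both tails. For $1\ll r\ll a_N$ it says that $\PP(\#L\le r)\sim\frac\chi2\Psi(r)$, which is the $\lambda^2$ predicted in \cite{BK}. (The analogous statement on $\ZZ^4$, about the expected volume of a ball, is in \cite{Liu}.) For $r\approx a_N$ it shows that Schweinsberg's normalizing sequence converges, and identifies the limit. For $r\gg a_N$ it gives the exact rate of decay. In dimension $4$ this rate is not quadratic in $r$: the logarithm is evaluated at $n/r$, and it fades as the path fills the torus.

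The upper tail does not change if one maximizes over all endpoints. Let $\diam\UU$ be the largest number of vertices in a path of $\UU$.

\begin{thm}\label{thm:diam}
Let $d\ge4$. If $r/a_N\to\infty$ and $r/n\to0$ then
\[
-\log\PP(\diam\UU>r)=(1+o(1))\,\frac\chi2\,\Psi(r).
\]
Further, $\PP(\diam\UU>\lambda a_N)\le Ce^{-c\lambda^2}$ for all $N$ and $\lambda>0$.
\end{thm}

In particular $\PP(\#L>\lambda a_N)\le Ce^{-c\lambda^2}$ for all fixed $b$ and $e$. The two theorems also prove the conjecture of \cite{HS}. At the end of section \ref{sec:diam} we deduce that the convergence theorem of \cite{ANS} holds in dimension $4$.

When $r$ is proportional to $n$ we determine $-\log\PP(\#L>r)$ only up to constants. The constant there should depend on the fine structure of the lattice, and we leave it open.

\begin{conj*}
For $0<\rho<1$, the quantity $n^{-1}\log\PP(\#L>\rho n)$ converges as $N\to\infty$.
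\end{conj*}

\subsection{About the proof}

Suppose a walk makes no long loops. After $t$ steps its loop-erasure has capacity about $\kappa t$ for some $\kappa$, so it is hit at rate $\kappa t/n$. The probability of no long loop up to time $T$ should therefore be $\exp(-\kappa T^2/2n)$. Taking for $T$ the time needed to produce $r$ vertices gives theorem \ref{thm:main}.

The first difficulty is that the walk defining $L$ makes very many long loops. We remove them with a determinant identity and eigenvalue interlacing, at a negligible cost.

The second difficulty is that a long path might avoid itself cheaply by arranging itself cleverly in space. To exclude this we cut the walk into blocks and measure capacity with a killed walk. The torus is finite, so the capacity of the union of the blocks falls short of the sum of their capacities by a definite amount. An energy inequality shows that such a shortfall can only arise if blocks are placed where the past is likely to be hit. A supermartingale turns this into a probability bound with the right constant. For the matching lower bound we spread the walk evenly using Eulerian circuits and then apply the Lov\'asz local lemma.

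Killing the walk, cutting it into blocks and measuring the blocks by a finite-time capacity are ideas of \cite{PR}, used also in \cite{S09}. Bounding a diameter by chaining along the subtrees spanned by random points goes back to Aldous \cite{A91}.

\subsection{Suggestions for reading}

Sections \ref{sec:loops} and \ref{sec:upper} contain the main ideas, and lemma \ref{lem:main} is the center of the paper. Section \ref{sec:blocks} states what we need about a single block. These statements are the expected ones, and their proofs, together with the results we quote about $\ZZ^d$, are in the appendix. Sections \ref{sec:lower} and \ref{sec:short} complete theorem \ref{thm:main}. Section \ref{sec:diam} proves theorem \ref{thm:diam}.

\subsection{Notation}

The constants $C,c>0$ depend only on $d$, unless we write $C(\delta)$ and the like. We write $x\approx y$ for $cx\le y\le Cx$, and $x\sim y$ for $x/y\to1$. Inside $\psi$ and in powers of logarithms, $\log x$ means $\max\{\log x,1\}$. Integer parts are omitted. Limits are taken along sequences in which $N$ and other quantities vary while the small parameters $\delta,\eps,\zeta$ are fixed, and ``whp'' means with probability tending to $1$. A statement proved along every sequence holds uniformly, and we use this freely.

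$X$ is the \emph{lazy} random walk, which stays put with probability $\frac12$. This does not affect $L$. We write $Y_t=\LE(X[0,t])$ for its loop-erasure and $\tau_A=\min\{t\ge0:X_t\in A\}$. Its transition matrix $P$ on $\TT$ is symmetric with spectrum in $[0,1]$, and
\begin{equation}\label{eq:heat}
|P^t(x,y)-1/n|\le Ct^{-d/2}e^{-ct/N^2}.
\end{equation}
Fix $\tm=CN^2$ such that $\frac12\le nP^t(x,y)\le2$ for $t\ge\tm$. Let $P_A$ be $P$ with the rows and columns of $A$ deleted, and let $\theta_A$ be its largest eigenvalue (with $\theta_\TT=0$).

On $\TT$ or on $\ZZ^d$ put
\[
H_u(A)=\sum_x\PP_x(\tau_A\le u),\qquad \cp_u(A)=\frac{H_u(A)}{u+1}.
\]
These are increasing and subadditive in $A$. By time reversal,
\[
\sum_x\PP_x(\tau_A=j)=\sum_{y\in A}\PP_y(X[1,j]\cap A=\emptyset).
\]
Hence $\cp_u(A)$ decreases in $u$, and on $\ZZ^d$ its limit is the capacity $\Cp(A)$. On $\TT$ let $h_u(A)=H_u(A)/n$, the probability that a stationary walk hits $A$ by time $u$. Since $1-h_u(A)=\langle1,P_A^u1\rangle/n\le\theta_A^u$,
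\begin{equation}\label{eq:htheta}
h_u(A)\ge1-\theta_A^u.
\end{equation}
Conversely, $\theta_A^{u'+u}\le\max_x\PP_x(\tau_A>u'+u)\le1-h_u(A)\min_{x,y}nP^{u'}(x,y)$. Taking $u'=\tm$ or $u'=N\sqrt u$ gives
\begin{equation}\label{eq:gap}
1-\theta_A\ge\frac{\cp_u(A)}{4n}\ \text{ if }u\ge\tm,\qquad
1-\theta_A\ge(1-o(1))\frac{\cp_u(A)}n\ \text{ if }\frac u{N^2}\to\infty.
\end{equation}

For the lazy walk on $\ZZ^d$ the typical length of $Y_t$ is $\ell(t)$ and its typical capacity is $\kappa(t)t$, where
\[
\ell(t)=\frac{\alpha t}{2\psi(t)},\qquad\kappa(t)=\frac{\alpha\beta}{4\psi(t)^3}.
\]
When $r$ is given we abbreviate $\psi=\psi(\min\{r,n/r\})$ and
\[
T=\frac{2r\psi}\alpha,\qquad\kappa=\frac{\alpha\beta}{4\psi^3},\qquad\Lambda=\frac{\kappa T^2}n=\chi\Psi(r).
\]
From now on $e$ is uniform.

\section{Long loops}\label{sec:loops}

For $A\subset B\subset\TT$ and $0\le z<1$ let $Z(A,B;z)=\det(I-zP_B)/\det(I-zP_A)$. Expanding the logarithms of the determinants gives
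\begin{equation}\label{eq:Z}
Z(A,B;z)=\frac{1-z\theta_B}{1-z\theta_A}\exp\Big(\sum_{t\ge1}\frac{z^t}tD_t(A,B)\Big),
\end{equation}
where $D_t(A,B)=(\tr P_A^t-\theta_A^t)-(\tr P_B^t-\theta_B^t)$. All eigenvalues are nonnegative, and by interlacing the $j$th largest eigenvalue of $P_B$ is at most that of $P_A$. Hence $D_t\ge0$.

A walk with loop-erasure $\gamma=(\gamma_0,\dots,\gamma_k)$ consists of a loop at $\gamma_0$, a step to $\gamma_1$, a loop at $\gamma_1$ avoiding $\gamma_0$, and so on. By Cramer's rule the generating function of the loops at $\gamma_i$ is a ratio of determinants, and the product telescopes (see \cite[chapter 9]{LL}). With $w=(4d)^{-k}$ this gives
\begin{align}
\sum_tz^t\,\PP_{\gamma_0}(Y_t=\gamma)&=z^kw\,Z(\emptyset,\gamma;z),\label{eq:free}\\
\EE_{\gamma_0}[z^{\tau_A};Y_{\tau_A}=\gamma]&=z^kw\,Z(A,A\cup\gamma;z).\label{eq:stopped}
\end{align}
In \eqref{eq:stopped} the path $\gamma$ meets $A$ exactly at its last vertex, and $z=1$ is allowed.

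The principal minors of $I-P$ of order $n-1$ are all equal, and their sum is the product of the nonzero eigenvalues. So $n\det(I-P_{\{e\}})=\lim_{z\uparrow1}\det(I-zP)/(1-z)$. Using \eqref{eq:stopped} with $A=\{\gamma_k\}$ we get, for $\gamma$ starting at $b$,
\begin{equation}\label{eq:law}
\PP(L=\gamma)=w\,(1-\theta_\gamma)\exp\Big(\sum_{t\ge1}\frac{D_t(\emptyset,\gamma)}t\Big).
\end{equation}

\begin{lem}\label{lem:below}
Let $z=1-m\in(0,1)$. Then
\begin{align}
\PP(L=\gamma)&\ge\frac{1-\theta_\gamma}{1-\theta_\gamma+m}\cdot m\sum_tz^t\,\PP_b(Y_t=\gamma),\label{eq:below1}\\
\PP_x(Y_{\tau_A}=\gamma)&\ge\frac{1-\theta_{A\cup\gamma}}{1-\theta_{A\cup\gamma}+m}\max\Big\{1,\frac m{1-\theta_A}\Big\}\EE_x[z^{\tau_A};Y_{\tau_A}=\gamma].\label{eq:below2}
\end{align}
\end{lem}

\begin{proof}
Compare \eqref{eq:law} with \eqref{eq:free}, and \eqref{eq:stopped} at $1$ with \eqref{eq:stopped} at $z$. Use \eqref{eq:Z}, the fact that $D_t\ge0$, and $\max\{1-\theta,m\}\le1-z\theta\le1-\theta+m$.
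\end{proof}

For the other direction fix an integer $S\ge1$. Let $E_t$ be the event that for every $j\le t$ with $X_j\in Y_{j-1}$, the vertex $X_j$ was visited during the $S$ steps preceding $j$. In words, no loop longer than $S$ has been erased. Write $p_t=P^t(0,0)$.

\begin{lem}\label{lem:above}
For every simple path $\gamma$ starting at $b$,
\[
\PP(L=\gamma)\le e^{D}\,\frac{h_S(\gamma)}S\sum_t\PP_b(Y_t=\gamma,\ E_t),\qquad
D=\sum_{t>S}\min\Big\{\#\gamma\cdot p_t,\ \frac{np_t-1}t\Big\}.
\]
\end{lem}

\begin{proof}
Write $\theta=\theta_\gamma$ and $D_t=D_t(\emptyset,\gamma)$. Let $f_i(z)$ be the generating function of the excursions from $\gamma_i$ to itself that avoid $\gamma_0,\dots,\gamma_{i-1}$. Then $\prod_i(1-f_i(z))^{-1}=Z(\emptyset,\gamma;z)$. Let $f_i^S$ be the part of $f_i$ of degree at most $S$.

Every erased loop lies inside one such excursion, so $E_t$ holds if all the excursions have length at most $S$. The power series $-\log(1-f_i^S)$ has nonnegative coefficients, and up to degree $S$ they agree with those of $-\log(1-f_i)$. Therefore
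\[
\sum_t\PP_b(Y_t=\gamma,\ E_t)\ge w\prod_i\frac1{1-f_i^S(1)}\ge w\exp\Big(\sum_{t\le S}\frac{1-\theta^t+D_t}t\Big).
\]
We compare this with \eqref{eq:law}. First, $D_t\le\tr P^t-1=np_t-1$. Also $D_t\le\tr P^t-\tr P_\gamma^t\le t\,\#\gamma\,p_t$, because the middle expression is the weight of the closed walks of length $t$ that meet $\gamma$. Hence $\sum_{t>S}D_t/t\le D$.

Next let $\varphi_t=\frac1t\sum_{j<t}\theta^j\le1$. Then $\varphi_{t+1}/\varphi_t\ge(t+\theta^t)/(t+1)\ge e^{-(1-\theta^t)/t}$. By \eqref{eq:htheta},
\[
(1-\theta)\exp\Big(-\sum_{t\le S}\frac{1-\theta^t}t\Big)\le(1-\theta)\varphi_S=\frac{1-\theta^S}S\le\frac{h_S(\gamma)}S.\qedhere
\]
\end{proof}

\section{Blocks}\label{sec:blocks}

A \emph{block} is a piece of the walk of duration $s$, which we write as $X[0,s]$. A time $j<s$ is a \emph{cut time} of the block if $X[0,j]\cap X[j+1,s]=\emptyset$.

\begin{defn*}
Let $0<\delta<\frac1{10}$, $S=\delta s$ and $u\ge s$. A block is \emph{regular} if every $S$ consecutive times include a cut time. In that case let $\sigma$ be the first cut time $\ge S$ and $\sigma'$ the last cut time $\le s-S$. The \emph{core} of the block is $K=\LE(X[\sigma+1,\sigma'])$, and we put $O=X[0,\sigma]\cup K\cup X[\sigma'+1,s]$. The block is \emph{good} if it is regular and
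\begin{align*}
\#K&\ge(1-C_1\delta)\ell(s),&\cp_u(K)&\ge(1-C_1\delta)\kappa(s)s,\\
\cp_s(O)&\le(1+C_1\delta)\kappa(s)s,&\cp_s(X[0,s])&\le C_1\kappa(s)s.
\end{align*}
Here $C_1$ is a sufficiently large constant.
\end{defn*}

Goodness is translation invariant, so different blocks are good independently. The next two lemmas are proved in the appendix.

\begin{lem}\label{lem:block}
Suppose $s\to\infty$, $\liminf u/s>0$ and $\kappa(s)s\max\{s,u\}/n\to0$.
\begin{enumerate}
\item $\#Y_s/\ell(s)\to1$ and $\cp_u(Y_s)/(\kappa(s)s)\to1$ in probability.
\item If $u\ge s$ then the block is good whp.
\item If $u\ge s$ and $\kappa(u)u^2/n\to0$ then $X[s,u]\cap X[0,s-S]=\emptyset$ whp.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:ld}
\begin{enumerate}
\item On $\TT$ or on $\ZZ^d$, for all $s$ and all $u\ge s/\log s$,
\[
\PP\big(\cp_u(X[0,s])>C\kappa(s)s\big)\le Ce^{-c\log^3s}.
\]
\item If $0<\delta\le1$, $s\ge C(\delta)$ and $\kappa(s)s^2\le n$, then for all $t\ge s$,
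\[
\PP\Big(\max_{j\le t}\#Y_j>(1+\delta)\frac ts\,\ell(s)\Big)\le\exp\Big(-\frac ts\log^3s\Big).
\]
\end{enumerate}
\end{lem}

Let $B_j=X[(j-1)s,js]$. We always use the same $S$ for the blocks and for $E_t$.

\begin{lem}\label{lem:stay}
On $E_t$, the cores of the regular blocks $B_j$ with $js\le t$ are disjoint subsets of $Y_t$. The core of $B_j$ is not visited during $[js,t]$.
\end{lem}

\begin{proof}
Let $\sigma$ be a cut time of a block, at distance at least $S$ from both its ends. We claim that $X[\sigma+1,t]$ avoids $Y_\sigma$. Otherwise let $i$ be the first time after $\sigma$ with $X_i\in Y_\sigma$. Then $X_i\in Y_{i-1}$, so $X_i=X_{i'}$ for some $i'\in[i-S,i-1]$. Minimality of $i$ forces $i'\le\sigma$. Both times then lie in the block, on opposite sides of $\sigma$, which is impossible.

Apply the claim to the two cut times $\sigma,\sigma'$ that define the core. It shows that $Y_{\sigma'}$ is $Y_\sigma$ followed by the core, and that $Y_{\sigma'}$ is not visited again.
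\end{proof}

\section{The upper bound}\label{sec:upper}

We need a capacity with a variational structure. For $z=1-m\in(0,1)$ let
\[
v_A(x)=1-\EE_xz^{\tau_A},\qquad
\CC(A)=m\sum_x\EE_xz^{\tau_A}=m^2\sum_{t\ge0}z^tH_t(A).
\]
Thus $v_A(x)$ is the probability that a walk killed at rate $m$ dies before reaching $A$. It vanishes on $A$, decreases as $A$ grows, and satisfies $v_A=m+zPv_A$ off $A$.

\begin{lem}\label{lem:energy}
Let $A,K\subset\TT$, $h=h_s(A)<1$ and $\mu=-s^{-1}\log(1-h)$. Then
\begin{gather}
\CC(A\cup K)-\CC(A)\ge\big(\min_Kv_A\big)^2\,\CC(K),\label{eq:energy}\\
\CC(K)\ge\Big(1-\frac2{mu}\Big)\cp_u(K),\qquad
\CC(A)\le mn\Big(\frac\mu{m+\mu}+h\Big).\label{eq:Cbounds}
\end{gather}
\end{lem}

\begin{proof}
Use the inner product $\mathcal E(f,f')=\langle f,(I-zP)f'\rangle$ and put $g_A=1-v_A$. The function $(I-zP)g_A$ is nonnegative, is supported on $A$, and has sum $\CC(A)$. Hence $\mathcal E(g_A,g_B)=\CC(A)$ whenever $A\subset B$. For $f=g_{A\cup K}-g_A$ this gives $\mathcal E(f,f)=\CC(A\cup K)-\CC(A)$. Since $f=v_A$ on $K$, we also have $\mathcal E(g_K,f)\ge\CC(K)\min_Kv_A$. Cauchy--Schwarz proves \eqref{eq:energy}.

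$\CC(K)$ is the average of $\cp_t(K)$ under the weights $m^2z^t(t+1)$, which form a distribution with mean at most $2/m$. Markov's inequality gives the first bound in \eqref{eq:Cbounds}.

Finally, $1-h_t(A)=\langle1,P_A^t1\rangle/n$ is the $t$th moment of a measure on $[0,1]$ of mass at most $1$. Jensen's inequality for $t\ge s$ and monotonicity for $t<s$ give $1-h_t(A)\ge(1-h)e^{-\mu t}$. Summing over $t$ gives $\CC(A)\le mn\big(1-(1-h)m/(m+\mu)\big)$.
\end{proof}

For the rest of this section and in the next one, assume that $r/a_N\to\infty$ and $r/n\to0$. Then $\Lambda\ge\chi(r/a_N)^2\to\infty$. Put $M=\kappa T/n$. For a small fixed $\eps$ put $s=\eps/M$ and $\delta=\eps^2$. Since $1/M\approx\psi^2n/r$,
\begin{equation}\label{eq:scales}
s\to\infty,\quad\kappa(s)\sim\kappa,\quad\ell(s)\sim\frac{rs}T,\quad\frac Ts=\frac\Lambda\eps,\quad\frac{\kappa s^2}n=\frac{\eps^2}\Lambda\to0.
\end{equation}
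So lemma \ref{lem:block} applies to blocks of duration $s$.

Let $\zeta$ be another small parameter. Put $m=M/\zeta$, and define goodness with $u=1/(\delta m)$, a constant multiple of $s$. Let $K_j$ be the core of $B_j$ if $B_j$ is good, and $K_j=\emptyset$ otherwise. Let
\[
F_j=\{B_{i'}\cap K_i=\emptyset\text{ for all }i<i'\le j\},\qquad J=(1-2\delta)T/s.
\]

\begin{lem}\label{lem:main}
If $\zeta$ is small and $\eps$ is small enough in terms of $\zeta$, then eventually
\[
\PP(F_J)\le\exp\big(-(\tfrac12-C\zeta)\Lambda\big).
\]
\end{lem}

\begin{proof}
We assume $\eps\le\zeta^3$, so that $ms=\eps/\zeta\le\zeta^2$. Put
\[
A_j=K_1\cup\dots\cup K_j,\qquad v_j=v_{A_j},\qquad V_j=v_j(X_{js})+ms\in[ms,2].
\]

\emph{Step 1: a supermartingale.} Condition on $X[0,js]$ and suppose $F_j$ holds, so that $X_{js}\notin A_j$. For $0\le t\le s$ let
\[
R_t=V_j^{-1}z^t\big(v_j(X_{js+t})+ms+mt\big)\,\mathbf 1\{X[js,js+t]\cap A_j=\emptyset\}.
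\]
Since $zPv_j=v_j-m$ off $A_j$, this is a supermartingale with $R_0=1$. Let $p=1-\zeta^2$, and call the index $j$ \emph{low} if $R_t<p$ for some $t\le s$.

We have $x^p\le1+p(x-1)$ for all $x\ge0$. By strict concavity there is $c_\zeta>0$ such that $e^{c_\zeta}x^p\le1+p(x-1)$ for $x\in[0,p]$. Let $\rho$ be the first time at which $R<p$, or $s$ if there is none. As $R^p$ is also a supermartingale,
\[
\EE\big[R_s^p\,e^{c_\zeta\mathbf 1\{j\text{ low}\}}\big]\le\EE\big[R_\rho^p\,e^{c_\zeta\mathbf 1\{j\text{ low}\}}\big]\le1+p(\EE R_\rho-1)\le1.
\]
On $F_{j+1}$ we have $R_s\ge z^s(V_{j+1}+ms)/V_j$, because $v_j\ge v_{j+1}$. Multiplying over $0\le j<J$ gives
\begin{equation}\label{eq:super}
\EE\big[\mathbf 1_{F_J}\,\Pi^p\,e^{c_\zeta\#\{\text{low indices}\}}\big]\le1,\qquad
\Pi:=\frac{ms}2\,z^{Js}\prod_{j=1}^J\Big(1+\frac{ms}{V_j}\Big).
\end{equation}

\emph{Step 2: exceptional blocks are few.} The probability that more than $\zeta^2J$ blocks fail to be good is at most $2^Jo(1)^{\zeta^2J}\le e^{-\Lambda}$. Next, $\Pi\ge\frac12ms\,e^{-2\Lambda/\zeta}$ always. So by \eqref{eq:super}, the probability that $F_J$ holds with more than $\zeta^2J$ low indices is at most
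\[
\frac2{ms}\exp\big(2\Lambda/\zeta-c_\zeta\zeta^2J\big).
\]
Since $J\ge\Lambda/2\eps$, this is at most $e^{-\Lambda}$ if $\eps$ is small enough in terms of $\zeta$.

\emph{Step 3: a deterministic bound on $\Pi$.} Suppose that $F_J$ holds and that neither exception of step 2 occurs. Let $\mathcal J$ be the set of $j<J$ such that $j$ is not low and $B_{j+1}$ is good. It omits at most $2\zeta^2J$ indices.

For $j\in\mathcal J$ we have $v_j\ge pV_j-2ms\ge V_j-4\zeta^2$ on all of $B_{j+1}$. Also $\CC(K_{j+1})\ge(1-C\delta)\kappa s$ by \eqref{eq:Cbounds}. Summing \eqref{eq:energy} over $j$,
\[
(1-C\delta)\kappa s\sum_{j\in\mathcal J}(V_j-4\zeta^2)_+^2\le\CC(A_J).
\]
By subadditivity, $h_s(A_J)\le(1+C\delta)J\kappa s^2/n\le(1+C\delta)\eps$. So in \eqref{eq:Cbounds} we have $\mu\le(1+C\eps)M$, and
\[
\CC(A_J)\le mn\Big(\frac\zeta{1+\zeta}+C\eps\Big)=\kappa T\Big(\frac1{1+\zeta}+\frac{C\eps}\zeta\Big).
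\]
It follows that $\sum_{j\in\mathcal J}(V_j-4\zeta^2)_+^2\le J(1-\zeta+C\zeta^2)$. Apply Cauchy--Schwarz, and bound $V_j$ by $2$ for the remaining indices. Since $J\to\infty$, we get
\[
\frac1J\sum_{j=1}^JV_j\le1-\frac\zeta2+C\zeta^2.
\]
The function $x\mapsto\log(1+ms/x)$ is convex and decreasing, $ms\le\zeta^2$, and $\log z\sim-m$. Therefore
\[
\Pi\ge\frac{ms}2\exp\Big(Jms\Big(\frac\zeta2-C\zeta^2\Big)\Big)\ge\frac\eps{2\zeta}\exp\big((\tfrac12-C\zeta)\Lambda\big).
\]
Markov's inequality applied to \eqref{eq:super} finishes the proof.
\end{proof}

\begin{lem}\label{lem:upper}
If $r/a_N\to\infty$ and $r/n\to0$ then $\PP(\#L>r)\le e^{-(1/2-o(1))\Lambda}$.
\end{lem}

\begin{proof}
Use lemma \ref{lem:above} with $h_S\le1$. By \eqref{eq:heat}, $D\le CnS^{-d/2}=C(\eps)nM^{d/2}$. We have $\Lambda=nM^2/\kappa$, and $\kappa M^{d/2-2}\to0$ both for $d=4$ and for $d\ge5$. So $D=o(\Lambda)$, and
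\[
\PP(\#L>r)\le\frac{e^{o(\Lambda)}}S\sum_t\PP(\#Y_t>r,\ E_t).
\]
Eventually $(1+\delta)J\ell(s)<r$. By lemma \ref{lem:ld}(2), each term with $t<Js$ is then at most $e^{-J\log^3s}\le e^{-\Lambda}$.

Now let $t\ge kJs$. By lemma \ref{lem:stay}, $E_t$ implies the event $F_J$ for each of $k$ consecutive groups of $J$ blocks. These events are independent, so $\PP(E_t)\le\PP(F_J)^k$. The whole sum is thus at most $T(e^{-\Lambda}+2\PP(F_J))$. Since $T/S=\Lambda/\eps^3=e^{o(\Lambda)}$, it remains to apply lemma \ref{lem:main} and let $\zeta\to0$.
\end{proof}

\section{The lower bound}\label{sec:lower}

We use two classical results. The first is the BEST theorem \cite[theorem 5.6.2]{St}. It implies that a connected directed multigraph in which every vertex $Q$ has in-degree and out-degree $f(Q)\ge1$ has at least $\prod_Q(f(Q)-1)!$ Eulerian circuits starting at a given vertex.

The second is the local lemma \cite[lemma 5.1.1]{AS}. Suppose each event in a finite family is independent of the events that are not its neighbors, and that the probabilities of any event and its neighbors add up to at most $\eps\le c$. Taking the weights in that lemma to be $1+C\eps$ times the probabilities, we find that none of the events occurs with probability at least $\exp(-(1+C\eps)\Sigma)$, where $\Sigma$ is the sum of all the probabilities.

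\begin{lem}\label{lem:lower}
If $r/a_N\to\infty$ and $r/n\to0$ then $\PP(\#L>r)\ge e^{-(1/2+o(1))\Lambda}$.
\end{lem}

\begin{proof}
Keep $\eps$, $s$ and $\delta=\eps^2$ as in \eqref{eq:scales}, and define goodness with $u=\max\{s,\tm\}$. Lemma \ref{lem:block} applies, since $\kappa sN^2/n=\eps N^2/T\to0$. Put $k=1/\eps$ and $J_0=(1+C_2\delta)T/(ks)$, where $C_2$ is a large constant.

\emph{Step 1: an evenly spread itinerary.} Choose $R=R(\delta)$ such that $X_s$ is within distance $R\sqrt s$ of $X_0$ with probability at least $1-\delta$. Partition $\TT$ into boxes with sides between $\delta'\min\{\sqrt s,N\}$ and twice that. Call two boxes \emph{near} if their distance is at most $R\sqrt s$. For the stationary walk let
\[
\mu(Q)=\PP(X_0\in Q),\qquad\mu(Q,Q')=\PP(X_0\in Q,X_s\in Q'),\qquad\pi(Q,Q')=\frac{\mu(Q,Q')}{\mu(Q)}.
\]
If $\delta'$ is small enough in terms of $\delta$, the local central limit theorem gives, for near boxes and all $x\in Q$, $y\in Q'$,
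\begin{equation}\label{eq:lclt}
P^s(x,y)\ge(1-\delta)\frac{\pi(Q,Q')}{\#Q'},\qquad\pi(Q,Q')\ge c(\delta).
\end{equation}
In particular every box is near at most $C(\delta)$ boxes. Moreover $J_0\mu(Q)\to\infty$, because both $T/s$ and $(T/s)s^{d/2}/n=\eps s^{d/2-2}/\kappa$ tend to infinity.

Form a multigraph on the boxes, with $f(Q,Q')=\lfloor J_0\mu(Q,Q')\rfloor$ edges from $Q$ to $Q'$ for every near pair (including $Q=Q'$). It is connected, and $f$ is symmetric. Its degrees satisfy $f(Q)\ge(1-2\delta)J_0\mu(Q)$, so $\pi(Q,Q')\ge(1-2\delta)f(Q,Q')/f(Q)$.

A \emph{round} is the sequence of boxes visited by an Eulerian circuit from a fixed box $Q_0$. Give a sequence the weight $\prod\pi(Q_{j-1},Q_j)$. By the BEST theorem, the total weight of the rounds is at least
\[
\prod_Q\frac1{f(Q)}\cdot\frac{f(Q)!}{\prod_{Q'}f(Q,Q')!}\prod_{Q'}\Big((1-2\delta)\frac{f(Q,Q')}{f(Q)}\Big)^{f(Q,Q')}.
\]
For each $Q$, once the factors $1-2\delta$ and $1/f(Q)$ are removed, what is left is the probability of the likeliest value of a multinomial variable with at most $(f(Q)+1)^{C(\delta)}$ values. Since $f(Q)\to\infty$, the product is at least $\exp(-3\delta\sum_Qf(Q))$.

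An \emph{itinerary} $Q_0,\dots,Q_J$ is a concatenation of $k$ rounds. Here $J=k\sum_Qf(Q)$ lies between $(1-2\delta)kJ_0$ and $kJ_0$, and the itineraries have total weight at least $e^{-3\delta J}$. We fix $C_2$ so that $(J-1)(1-C_1\delta)\ell(s)>r$.

Given an itinerary, let $\QQ$ be the following law. The points $X_{js}$ are independent and uniform in $Q_j$, and given these points the blocks are independent random walk bridges. By \eqref{eq:lclt}:
\begin{itemize}
\item[(a)] The law of the walk started uniformly in $Q_0$, restricted to the itinerary, is at least $(1-\delta)^J$ times the weight of the itinerary times $\QQ$.
\item[(b)] The $\QQ$-law of one block, or of two consecutive blocks, is at most $C(\delta)$ times the law of the walk started uniformly in the appropriate box.
\item[(c)] The $\QQ$-laws of the blocks of one round add up to at most $(1+2\delta)J_0$ times the law of a stationary block.
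\end{itemize}
For (c), note that the law of a block from $Q$ to $Q'$ has density at most $1/((1-\delta)\mu(Q,Q'))$ with respect to the stationary law, and that there are $f(Q,Q')$ such blocks in a round.

\emph{Step 2: no long loops.} Let $\mathcal A_j$ be the event that $B_j$ is not good, or that $j<J$ and the concatenation of $B_j$ and $B_{j+1}$ has $S$ consecutive times with no cut time. For $j\ge i+2$ let $\mathcal A_{ij}$ be the event that $B_i$ and $B_j$ are good and $B_j$ meets $O_i$, the set $O$ of the block $B_i$.

By (b) and lemma \ref{lem:block}, used for durations $s$ and $2s$, we have $\QQ(\mathcal A_j)=o(1)$ uniformly in $j$. Under $\QQ$, collections of blocks that are neither equal nor adjacent are independent. So by (c), for each $i$ and each round,
\[
\sum_{j\text{ in the round},\ j\ge i+2}\QQ(\mathcal A_{ij})\le(1+C\delta)J_0\frac{\kappa s^2}n.
\]
Similarly, since $O_i\subset B_i$ and a good $B_j$ has $\cp_s(B_j)\le C\kappa s$, we get $\sum_i\QQ(\mathcal A_{ij})\le CkJ_0\kappa s^2/n\le C\eps$ for each $j$.

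Thus the events involving any given block have total probability at most $C\eps$, and the local lemma applies. The sum of all the probabilities is at most
\[
o(J)+(1+C\delta)\frac{k(k+1)}2J_0^2\,\frac{\kappa s^2}n\le(\tfrac12+C\eps)\Lambda.
\]
Let $G$ be the event that none of the $\mathcal A_j$ and $\mathcal A_{ij}$ occurs. Use (a), sum over the itineraries, and note that $\delta J\le C\eps\Lambda$. This gives $\PP(G)\ge\exp(-(\frac12+C\eps)\Lambda)$. As $G$ is translation invariant, the starting point is irrelevant.

On $G$ we claim that $Y_{js}\subset O_1\cup\dots\cup O_j$, and that $Y_{js}$ has an initial segment which contains $K_1,\dots,K_j$, ends with $K_j$, and is never hit by $B_{j+1}$. This follows by induction. The block $B_{j+1}$ avoids $O_1,\dots,O_{j-1}$. Because $\mathcal A_j$ fails, it also avoids $B_j$ up to the end of its core, so the initial segment stays intact. After its cut time $\sigma\ge S$, the block $B_{j+1}$ avoids all of $B_j$ as well as its own beginning. Hence $K_{j+1}$ is appended intact.

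\emph{Step 3: back to $L$.} On $G$, for every $t\in[(J-1)s,Js]$ the path $Y_t$ contains $J-1$ disjoint good cores. So $\#Y_t>r$, and by \eqref{eq:gap} we have $1-\theta_{Y_t}\ge c\kappa s/n=c\eps/T$. Now \eqref{eq:below1} with $m=1/T$ gives
\[
\PP(\#L>r)\ge c\eps\,\frac sT\,\PP(G)\ge\exp\big(-(\tfrac12+C\eps+o(1))\Lambda\big).
\]
Let $\eps\to0$.
\end{proof}

\section{Short paths}\label{sec:short}

\begin{lem}\label{lem:short}
If $r\to\infty$ and $r/a_N\to0$ then $\PP(\#L\le r)\sim\Lambda/2$.
\end{lem}

\begin{proof}
In this range $\Lambda\to0$ and $\psi(T)\sim\psi$. Fix a small $\delta$.

We start with the lower bound. Since $\kappa TN^2/n\le C\sqrt\Lambda\to0$, we can choose $u\ge T$ with $u/N^2\to\infty$ and $\kappa Tu/n\to0$. Let $\delta T\le t\le(1-\delta)T$. By lemma \ref{lem:block}(1) and \eqref{eq:gap}, whp $\#Y_t\le r$ and $1-\theta_{Y_t}\ge(1-\delta)\kappa t/n$. Apply \eqref{eq:below1} with $m=\delta/T$, noting that $\kappa t/n=o(m)$. We get
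\[
\PP(\#L\le r)\ge(1-C\delta)\sum_{t=\delta T}^{(1-\delta)T}\frac{\kappa t}n\ge(\tfrac12-C\delta)\Lambda.
\]

For the upper bound take $u=s=\delta T$ and $S=\delta s$. We first check that $D=o(1)$ in lemma \ref{lem:above} whenever $\#\gamma\le r$. Fix $\omega>1$. By \eqref{eq:heat}, the terms with $t\ge\omega N^2$ contribute at most $C\omega^{-d/2}$. Other terms exist only if $S<\omega N^2$. Since $r\le C(\delta)S/\psi$, they contribute at most
\[
CrS^{1-d/2}+\frac{r\omega N^2}n\le\frac{C(\delta)}\psi\big(S^{2-d/2}+\omega^2N^{4-d}\big),
\]
which tends to $0$ both for $d=4$ and for $d\ge5$. As $\omega$ is arbitrary, $D=o(1)$. Thus
\[
\PP(\#L\le r)\le\frac{1+o(1)}n\sum_t\EE\big[\cp_S(Y_t);\ \#Y_t\le r,\ E_t\big].
\]
Lemma \ref{lem:ld}(1) and subadditivity give $\EE[\cp_S(Y_t)^2]\le C\kappa^2(t+S)^2$. We split the sum into three parts, with $C_3$ a large constant.

The terms with $t\le\delta T$ contribute at most $C\delta^2\kappa T^2$. For $\delta T\le t\le(1+C_3\delta)T$, lemma \ref{lem:block}(1) and the second moment bound give $\EE\cp_S(Y_t)\sim\kappa t$, so these terms contribute at most $(\frac12+C\delta)\kappa T^2$. For larger $t$, lemma \ref{lem:stay} shows that on $\{\#Y_t\le r\}\cap E_t$ at least a fraction $\delta$ of the first $j=\lfloor t/s\rfloor$ blocks are not good. This has probability at most $(2\,o(1)^\delta)^j$. By Cauchy--Schwarz these terms contribute $o(\kappa T^2)$. Let $\delta\to0$.
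\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Passing to a subsequence, we may assume that $r/a_N$ converges in $[0,\infty]$. If the limit is $\infty$ use lemmas \ref{lem:upper} and \ref{lem:lower}. If it is $0$ use lemma \ref{lem:short}.

For the remaining case we quote \cite{PR} for $d\ge5$ and \cite[corollary 1.2]{S09} for $d=4$: there are numbers $c_N$, bounded away from $0$ and $\infty$, such that
\[
\PP(\#L>\lambda c_Na_N)\to e^{-\lambda^2/2}\quad\text{for every fixed }\lambda\ge0.
\]
If $\lambda_N\to\infty$ slowly enough, it follows that $-\log\PP(\#L>\lambda_Nc_Na_N)\sim\lambda_N^2/2$. By the case already proved, the same quantity is asymptotic to $\chi c_N^2\lambda_N^2/2$. Hence $c_N\to\chi^{-1/2}$. This settles the remaining case, since $\Psi(\lambda a_N)\to\lambda^2$.

The asymptotic formula gives the uniform estimate for $C_4\le r\le n/C_4$, with $C_4$ large. In the other ranges we may assume that $N$ is large. For $r\le C_4$ we have $1/n\le\PP(\#L\le r)\le C/n$. For $r\ge n/C_4$, monotonicity gives $\PP(\#L>r)\le e^{-cn}$, while $L$ equals a given Hamiltonian path from $b$ with probability at least $(4d)^{-n}/n$.
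\end{proof}

\section{The diameter}\label{sec:diam}

Let $x_1,x_2,\dots$ be independent uniform points and let $\UU_k$ be the subtree of $\UU$ spanned by the first $k$ of them. By Wilson's algorithm \cite{W96}, given $\UU_k$, the path in $\UU$ from any vertex to $\UU_k$ is a loop-erased walk stopped on $\UU_k$. We will show that $\UU_k$ quickly becomes easy to hit from everywhere.

In this section put $\kappa=\kappa(\sqrt n)$ and $T_*=\sqrt{n/\kappa}$, and note that $N^2=o(T_*)$. For $1\le q\le2\log^8N$ let $s=T_*/q$. Then
\[
\kappa(s)\sim\kappa,\qquad\kappa s^2/n=q^{-2},\qquad\ell(s)\approx a_N/q.
\]
Define $v_A$ and $\CC$ with $m=1/(32s)$, and call $A$ \emph{$q$-dense} if $v_A\le\frac12$ everywhere.

\begin{lem}\label{lem:grow}
Let $q$ and $N$ be large, and let $A\ne\emptyset$ be a set that is not $q$-dense. Let $\gamma$ be the loop-erased walk from a uniform point to $A$. Then with probability at least $cq^{-4}$ we have $\CC(A\cup\gamma)-\CC(A)\ge c\kappa s$.
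\end{lem}

\begin{proof}
We argue along a sequence with $q\to\infty$. Let $u=128s+\tm$, so that $u=o(T_*)$. Define goodness with this $u$ and a fixed $\delta$ such that $C_1\delta\le\frac14$. Write $v=v_A$, $W=\{v\ge\frac14\}$, $w=\#W/n$ and $h=h_u(A)$.

The process $v(X_t)+mt$ is a submartingale. This has two consequences. First, from a point where $v>\frac12$ the walk is in $W$ at time $s$ with probability at least $\frac7{32}$. Since $P^s(x,y)\le Cq^2/n$, we get $w\ge cq^{-2}$. Second, by optional stopping, a walk started in $W$ satisfies $v\ge\frac18$ throughout $[0,s]$ with probability at least $\frac3{32}$.

For $x\notin W$ we have $(1-e^{-1/2})\PP_x(\tau_A>16s)\le v(x)<\frac14$, so $\PP_x(\tau_A\le u)\ge\frac13$. Hence $h\ge(1-w)/3$, and $\max\{w,h\}\ge\frac14$.

Let $X_0$ be uniform, and define three events.
\begin{itemize}
\item $G_1$: we have $X_0\in W$, the block $X[0,s]$ is good, $v\ge\frac18$ on it, and $X[s,u]$ avoids $X[0,s-S]$.
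\item $G_2$: the walk $X[2u,3u]$ hits $A$.
\item $G_3$: the walk $X[u,3u]$ hits $X[0,s-S]$.
\end{itemize}
By lemma \ref{lem:block} we have $\PP(G_1)\ge cw$. Since $u\ge\tm$, it follows that $\PP(G_1\cap G_2)\ge cwh$.

We bound $\PP(G_1\cap G_2\cap G_3)$ in two ways. It is $o(w)$ by lemma \ref{lem:block}(3), used with $3u$. Also, since $u-s\ge\tm$, it is at most
\[
2\,\EE\big[\mathbf 1\{X'[u,2u]\text{ hits }A\}\;h_s(X'[0,2u])\big],
\]
where $X'$ is a stationary walk. By lemma \ref{lem:ld}(1) and subadditivity, $h_s(X'[0,2u])\le C\kappa su/n=o(1)$ outside an event of probability $o(1/n)$. As $h\ge1/n$, this second bound is $o(h)$. Since $wh\ge\frac14\min\{w,h\}$, we conclude that $\PP(G_1\cap G_2\setminus G_3)\ge cwh$.

On this event $s<\tau_A\le3u$, and $Y_{\tau_A}$ contains the core of $X[0,s]$. Call a path \emph{successful} if it contains a set $K$ with $\min_Kv\ge\frac18$ and $\cp_u(K)\ge\kappa s/2$. We have shown that
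\[
\EE\big[(1-1/u)^{\tau_A};\ Y_{\tau_A}\text{ is successful}\big]\ge cwh.
\]
Now apply \eqref{eq:below2} with killing rate $1/u$. By \eqref{eq:gap}, for a successful path the first factor there is at least $c\min\{1,\kappa su/n\}\ge cq^{-2}$. By \eqref{eq:htheta} we have $h\ge c\min\{1,u(1-\theta_A)\}$, so the second factor is at least $c/h$.

Hence $\gamma$ is successful with probability at least $cq^{-2}w\ge cq^{-4}$. Since $mu\ge4$, lemma \ref{lem:energy} shows that a successful path increases $\CC$ by at least $c\kappa s$.
\end{proof}

\begin{lem}\label{lem:net}
Let $N$ be large and $C\le q\le\log^8N$. With probability at least $1-Ce^{-c\sqrt q}$, every vertex is within distance $Ca_N/\sqrt q$ of $\UU_{q^8}$ in the tree $\UU$.
\end{lem}

\begin{proof}
We always have $\CC\le mn\le q^2\kappa s$. So the increase described in lemma \ref{lem:grow} can happen at most $Cq^2$ times. As long as $\UU_k$ is not $q$-dense, each new point causes such an increase with conditional probability at least $cq^{-4}$. By comparison with a binomial variable, $\UU_{q^8}$ is $q$-dense with probability at least $1-e^{-cq^4}$.

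If $A$ is $q$-dense then $\PP_x(\tau_A>64s)\le\frac12(1-e^{-2})^{-1}<0.6$ for every $x$. Hence $\PP_x(\tau_A>64s\sqrt q)\le Ce^{-c\sqrt q}$. Together with lemma \ref{lem:ld}(2) this gives
\begin{equation}\label{eq:branch}
\PP_x\big(\#Y_{\tau_A}>Ca_N/\sqrt q\big)\le Ce^{-c\sqrt q}\quad\text{for every }x.
\end{equation}

Use these facts for $q_j=2^jq$, up to the first $j_*$ with $q_{j_*}\ge\log^8N$, and put $k_j=q_j^8$. For $j<j_*$, apply \eqref{eq:branch} to $x_1,\dots,x_{k_{j+1}}$. It shows that all of $\UU_{k_{j+1}}$ is within distance $Ca_N/\sqrt{q_j}$ of $\UU_{k_j}$, except with probability $Cq_j^8e^{-c\sqrt{q_j}}$. For $j=j_*$, apply it to all $n$ vertices, which is affordable because $\sqrt{q_{j_*}}\ge\log^4N$. Sum the distances and the probabilities over $j$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:diam}]
Since $\diam\UU\ge\#L$, only an upper bound on the probability is needed. Let $\lambda=r/a_N\to\infty$. If $\lambda\ge\log N$ then $\log n=o(\Psi(r))$, and it is enough to use theorem \ref{thm:main} and
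\[
\PP(\diam\UU>r)\le n^2\,\PP(\#L>r).
\]
If $\lambda\le\log N$ then $\Psi(r)\sim\lambda^2$. Lemma \ref{lem:net} with $q=\lambda^6$, and a union bound over the pairs among $x_1,\dots,x_{q^8}$, give
\[
\PP(\diam\UU>r)\le\lambda^{96}\,\PP(\#L>r-a_N)+Ce^{-c\lambda^3}.
\]
Theorem \ref{thm:main} again gives the claim.

It follows that $\PP(\diam\UU>r)\le e^{-c\Psi(r)}\le e^{-c(r/a_N)^2}$ for $Ca_N\le r\le cn$. For $cn\le r<n$ use monotonicity and $(r/a_N)^2\le n$. Smaller $r$, and bounded $N$, are absorbed in the constant $C$.
\end{proof}

\subsection{A remark on the scaling limit}

Lemma \ref{lem:net} also extends the theorem of \cite{ANS} to the critical dimension.

\begin{cor*}
Let $d=4$. Give $\UU$ the uniform probability measure and multiply its distances by $\sqrt\chi/a_N$. Then it converges in law, in the Gromov--Hausdorff--Prokhorov topology, to the continuum random tree, normalized so that the distance between two random points has density $te^{-t^2/2}$.
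\end{cor*}

\begin{proof}
By \cite[theorem 1.1]{S09} and the limit $c_N\to\chi^{-1/2}$, the distances between $x_1,\dots,x_k$ converge jointly for every $k$. By \cite[theorem 6.1]{ALW}, used as in \cite{ANS}, it is enough to prove that for each fixed radius the smallest mass of a ball stays bounded away from $0$ in probability.

Fix $\eps>0$ and take $k$ large and then $N$ large. By lemma \ref{lem:net}, with probability at least $1-\eps$ every vertex is within $\eps$ of $\UU_k$. The tree $\UU_k$ is determined by the distances between the $x_i$, and the limit is compact with a measure of full support. So with probability at least $1-\eps$ every point of $\UU_k$ is within $\eps$ of one of $x_1,\dots,x_k$.

On the other hand, if some ball of radius $2\eps$ has mass less than $1/2k$, then $x_1,\dots,x_k$ all miss it with conditional probability at least $\frac12$. Such a ball therefore exists with probability at most $4\eps$. As $\eps$ is arbitrary, this is the required bound.
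\end{proof}

\appendix
\section{Proofs of the routine facts}
\renewcommand{\thelem}{A.\arabic{lem}}
\setcounter{lem}{0}

We quote four results on the simple (not lazy) random walk on $\ZZ^d$. Let $\eta$ be its infinite loop-erasure, and let $\rho(t)$ be the number of vertices of $\eta$ whose last visit occurs by time $t$. Capacity is the sum of the escape probabilities.

\begin{itemize}
\item[(K1)] There is $\alpha>0$ such that $\rho(t)\psi(t)/t\to\alpha$ in probability and in mean. For $d\ge5$ this is \cite[theorem 7.7.2]{L91}. For $d=4$ it is the weak law \cite[theorem 7.7.5]{L91} combined with the asymptotics of the escape probability in \cite[theorem 1.1]{LSW}; see \cite[section 2.2]{Liu}.
\item[(K2)] There is $\beta>0$ such that $\Cp(\eta[0,k])\psi(k)^2/k\to\beta$ almost surely. This is due to Markering \cite[theorems 1.4 and 1.8]{M}.
\item[(K3)] For $d=4$, an interval $[t',t]$ with $t-t'\ge t/\log^6t$ contains no cut time of the infinite walk with probability at most $C\log\log t/\log t$ \cite[lemma 7.7.4]{L91}. For $d\ge5$ the cut times almost surely have a positive density \cite[section 7.7]{L91}.
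\item[(K4)] For $d=4$, the range up to time $t$ has expected capacity at most $Ct/\log t$ (see \cite{ASS}).
\end{itemize}

The lazy walk is an independent time change of the simple one, with half the speed and half the escape probabilities. So for the lazy walk $\rho(t)/\ell(t)\to1$ in $L^1$, and the capacity of $\eta[0,k]$ is asymptotic to $\kappa(t)t$ when $k\sim\ell(t)$. From now on all walks are lazy.

\begin{lem}\label{lem:Z}
On $\ZZ^d$ let $\Gamma(t)$ be the longest run of times in $[0,t]$ with no cut time of the infinite walk, and let $\Xi(t)=\max_{i\le j\le t}\#\LE(X[i,j])$. Then $\EE\Gamma(t)=o(\ell(t))$, and both $\Xi(t)/\ell(t)$ and $\#Y_t/\ell(t)$ tend to $1$ in $L^1$.
\end{lem}

\begin{proof}
It is enough to bound $\EE\Gamma$ for the simple walk. For $d\ge5$, positive density gives $\Gamma(t)/t\to0$. For $d=4$, cut $[0,t]$ into windows of length $t/\log^6t$. Then $\Gamma(t)$ is at most the length of two windows plus the total length of the windows with no cut time. By (K3), $\EE\Gamma(t)\le Ct\log\log t/\log t$.

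Between the first and last cut times in $[i,j]$, the path $\LE(X[i,j])$ agrees with $\eta$. So $\#\LE(X[i,j])$ differs from $\rho(j)-\rho(i)$ by at most $2\Gamma(t)+2$. Now use (K1).
\end{proof}

\begin{lem}\label{lem:fin}
For finite $A\subset\ZZ^d$ and $u,u_0\ge1$,
\[
\big(1-C\Cp(A)\,u_0^{1-d/2}\big)\cp_u(A)\le(1+u_0/u)\Cp(A).
\]
\end{lem}

\begin{proof}
Let $e_A(y)$ be the escape probability from $y\in A$, and let $e_A=0$ off $A$. The last exit decomposition gives $\sum_{j\ge0}\EE_ye_A(X_j)=1$ for $y\in A$. The terms with $j>u_0$ contribute at most $C\Cp(A)u_0^{1-d/2}$. By the Markov property at $\tau_A$,
\[
(u+u_0+1)\Cp(A)=\sum_x\EE_x\sum_{j\le u+u_0}e_A(X_j)\ge H_u(A)\big(1-C\Cp(A)u_0^{1-d/2}\big).\qedhere
\]
\end{proof}

If $X'$ is an independent walk from $0$ then $H_u(A)=\EE\#(A-X'[0,u])$, both on $\ZZ^d$ and on $\TT$. In particular, projecting a set to $\TT$ cannot increase $H_u$.

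Below we cut the walk into \emph{pieces} of duration
\[
s_1=\min\{s,N^2\}/\log^4s,
\]
assuming that $s\to\infty$ and $\kappa(s)s^2\le n$. Then $s_1\to\infty$ and $\psi(s_1)\sim\psi(s)$. Call a piece of the walk on $\ZZ^d$ \emph{small} if its $\ell^\infty$-diameter is at most $N/8$. A piece fails to be small with probability at most $Ce^{-c\log^4s}$.

\begin{proof}[Proof of lemma \ref{lem:ld}]
For (1) we may work on $\ZZ^d$. If $d\ge5$ the claim follows from $\cp_u(A)\le\#A$. If $d=4$, cut $X[0,s]$ into $\log^4s$ parts of duration $s/\log^4s$. For large $s$, lemma \ref{lem:fin} with $u_0=u$ shows that $\cp_u\le4\Cp$ for each part. The capacities of the parts are independent and at most $1+s/\log^4s$. By (K4) their means are at most $Cs/\log^5s$. Chernoff's bound gives (1).

For (2), consider the vertices of $Y_j$ whose last visit up to time $j$ falls in a given piece. They form the loop-erasure of a subinterval of that piece. Hence $\max_{j\le t}\#Y_j$ is at most a sum of $\lceil t/s_1\rceil$ independent copies of the torus version of $\Xi(s_1)$. A small piece projects injectively to $\TT$. So by lemma \ref{lem:Z} these variables have mean $(1+o(1))\ell(s_1)$, and they are bounded by $s_1+1$. Chernoff's bound gives the estimate $\exp(-c(\delta)t/(s_1\psi(s)))$, which is stronger than claimed.
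\end{proof}

\begin{lem}\label{lem:wrap}
Assume the hypotheses of lemma \ref{lem:block}, and let $X$ be the walk on $\ZZ^d$. Then whp the projection to $\TT$ is injective on $X[0,s]$. Further, the largest amount by which projection decreases $\cp_u(A)$, over all $A\subset X[0,s]$, has expectation $o(\kappa(s)s)$.
\end{lem}

\begin{proof}
Write $\kappa=\kappa(s)$. The Gaussian upper bound for the heat kernel gives
\begin{equation}\label{eq:wrap}
\PP_0(X_t+y\in N\ZZ^d\setminus\{0\})\le C/n\quad\text{for all }t\ge0\text{ and }\|y\|_\infty\le N/2.
\end{equation}
By lemma \ref{lem:ld}(1), the difference set of two independent pieces has expected size at most $C\kappa s_1^2$.

Whp all the pieces of $X[0,s]$ are small, and then each of them projects injectively. Take two different pieces, condition on their increments, and suppose they are small. The difference between a point of one and a point of the other equals a known vector of norm at most $N/4$, plus an independent random walk increment across the gap between the pieces. By \eqref{eq:wrap}, the probability that the pieces contain distinct congruent points is at most $C/n$ times the size of their difference set. Summing over pairs of pieces gives $C\kappa s^2/n\to0$. This proves the first claim.

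For the second, cut $X'[0,u]$ into pieces too. For a piece $I$ of $X$ and a piece $J$ of $X'$ let $\Delta_{IJ}=X[I]-X'[J]$. These sets cover $A-X'[0,u]$. So the number of points lost in projecting $A-X'[0,u]$ is at most
\[
\sum_{I\text{ or }J\text{ not small}}\#\Delta_{IJ}\;+\sum_{I,J,I',J'\text{ small}}\ \sum_{y\in N\ZZ^d\setminus\{0\}}\#\big(\Delta_{IJ}\cap(\Delta_{I'J'}+y)\big).
\]
This bound does not depend on $A$. The first sum has expectation at most $Csu\,e^{-c\log^4s}$.

In the second sum, condition on the increments of the four pieces. As before, \eqref{eq:wrap} bounds the conditional expectation of the inner sum by $(C/n)\,\#\Delta_{IJ}\,\#\Delta_{I'J'}$. If $I\ne I'$ and $J\ne J'$ the two sizes are independent, and these terms contribute at most $C(\kappa su)^2/n$. In the other terms we bound each size by $(s_1+1)^2$. They contribute at most
\[
\frac{C(su)^2}n\Big(\frac{s_1}s+\frac{s_1}u\Big)=O\Big(\frac{(\kappa su)^2}n\Big).
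\]
Since $\kappa su/n\to0$, the expected decrease of $H_u$ is $o(\kappa su)$.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:block}]
By lemma \ref{lem:wrap} it is enough to prove the claims on $\ZZ^d$. For (3) we use that lemma with $u$ in place of $s$. Write $\kappa=\kappa(s)$. By lemma \ref{lem:Z}, $\#Y_s/\ell(s)\to1$ and $\Gamma(s)/s\to0$ in probability. In particular, whp the block is regular and the infinite walk has a cut time in $[s-S,s)$. This proves (3).

The path $Y_s$ consists of $\eta[0,k]$, where $k/\ell(s)\to1$ in probability, followed by a remainder. For every fixed $\delta'>0$ the remainder lies in $X[s-\delta's,s]$ whp. By lemma \ref{lem:ld}(1) its capacity is then at most $C\delta'\kappa s$ whp. So (K2) gives $\Cp(Y_s)/(\kappa s)\to1$ in probability. Lemma \ref{lem:fin} with $u_0=u/\sqrt{\log s}$, together with $\cp_u\ge\Cp$, gives the same for $\cp_u$. This proves (1).

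Finally, for a regular block $K\subset Y_s$, and both $Y_s$ and $O$ are contained in $K\cup X[0,2S]\cup X[s-2S,s]$. By lemma \ref{lem:Z}, whp each of the two end segments contributes at most $3\delta\ell(s)$ vertices to $Y_s$. By lemma \ref{lem:ld}(1), whp each of them has $\cp_u\le\cp_s\le C\delta\kappa s$, and also $\cp_s(X[0,s])\le C\kappa s$. Now (2) follows from (1), applied with $u$ and with $s$, provided $C_1$ is large enough.
\end{proof}

\end{document}
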